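\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hA}{\widehat{A}}
\newcommand{\pO}{\partial\Omega}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Transference of $L^p$ Boundary Estimates\\ in Elliptic Homogenization}
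\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $L^p$ boundary value problems in a Lipschitz domain for elliptic systems
$\cL_\e=-\dv(A(X/\e)\nabla)$, where $A$ is Dini continuous and need not be symmetric or periodic.
For each $1<p<\infty$ we prove that the $L^p$ regularity estimate, or the $L^p$ Neumann estimate,
holds uniformly in $\e$ and in translations of $A$ if and only if it holds for the homogenized matrix
and for the matrices obtained by freezing $A$. Uniform estimates for the Dirichlet problem follow.
The only structural assumption is a square Dini rate of homogenization, and the exponent two is sharp.
A large-scale version holds for measurable coefficients.
\end{abstract}

\section{Introduction}

The purpose of this paper is to determine when the uniform boundary estimates of
Kenig and Shen \cite{KS2} hold in $L^p$, for systems that may be neither symmetric nor periodic.
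Throughout, $\Omega\subset\R^d$, $d\ge3$, is a bounded Lipschitz domain with connected boundary,
dilated so that $\diam\Omega=1$. We consider the operators
\[
\cL_\e=-\dv(A_\e\nabla),\qquad A_\e(X)=A(X/\e),\quad \e>0,
\]
acting on functions with values in $\R^m$. All coefficient matrices $A=(a_{ij}^{\alpha\beta})$ are real and satisfy
\begin{equation}\label{ell}
A\xi\cdot\xi\ge\mu|\xi|^2,\qquad |A\xi|\le\mu^{-1}|\xi|\qquad\text{for }\xi\in\R^{m\times d}.
\end{equation}

In place of periodicity we assume that there are a constant matrix $\hA$ satisfying \eqref{ell}
and a nonincreasing function $\omega$ with the following property.
If $B$ is a ball of radius $r\ge1$ and $u\in H^1(B)$ solves $\dv(A\nabla u)=0$, then
\begin{equation}\label{hom}
\Big|\int_B(A-\hA)\nabla u\cdot\Phi\Big|\le r\,\omega(r)\|\nabla u\|_{L^2(B)}\|\nabla\Phi\|_{L^2(B)}
\quad\text{for }\Phi\in H^1_0(B;\R^{m\times d}),
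\end{equation}
and the same is true for the adjoints $A^*,\hA^*$. We require the square Dini condition
\begin{equation}\label{sq}
\int_1^\infty\omega(r)^2\,\frac{dr}{r}<\infty.
\end{equation}
By Theorem \ref{thm-rate} below, these conditions hold for all periodic matrices and for a large class of
almost periodic ones. For estimates below the scale $\e$ we also assume that
\begin{equation}\label{dini}
|A(X)-A(Y)|\le\tau(|X-Y|),\quad\text{with $\tau$ nondecreasing and }\int_0^1\tau(s)\frac{ds}{s}<\infty.
\end{equation}

Let $\delta(X)=\dist(X,\pO)$ and $\gamma(x)=\{X\in\Omega:|X-x|<a\delta(X)\}$, with $a$ large and fixed.
For $x\in\pO$ and $t\ge0$ put
\[
[F]_S=\Big(\frac1{|S|}\int_{S\cap\Omega}|F|^2\Big)^{1/2},\qquad
\cN_t(F)(x)=\sup_{X\in\gamma(x)}[F]_{B(X,\,t+\delta(X)/2)}.
\]
Thus $\cN=\cN_0$ is the averaged nontangential maximal function. We write $\|\cdot\|_p$ for the norm of $L^p(\pO)$.
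We say that $(\sR)_p$, respectively $(\sN)_p$, \emph{holds for a matrix} $A$ if
\[
\|\cN(\nabla u)\|_p\le C\|\nabla_{tan}u\|_p,\qquad\text{respectively}\qquad
\|\cN(\nabla u)\|_p\le C\|n\cdot A\nabla u\|_p,
\]
for every solution $u\in H^1(\Omega)$ of $\dv(A\nabla u)=0$ for which the right side is finite.
The letter $\sB$ stands for either $\sR$ or $\sN$. We always take $1<p<\infty$ and $q=p/(p-1)$.

Our main results are as follows.

\begin{thm}\label{thm-main}
Suppose that $A$ satisfies \eqref{ell}--\eqref{dini}. The following are equivalent.

{\rm(i)} $(\sB)_p$ holds for the matrices $A(Y+\cdot/\e)$, with a constant independent of $\e>0$ and $Y\in\R^d$.

{\rm(ii)} $(\sB)_p$ holds for $\hA$ and for each constant matrix in the closure of $\{A(Y):Y\in\R^d\}$.
\end{thm}

\begin{thm}\label{thm-solve}
Assume \eqref{ell}--\eqref{dini} and condition {\rm(ii)}. In the statements below, boundary values are
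nontangential limits a.e., and $C$ is independent of $\e>0$.

{\rm(a)} If $\sB=\sR$, each $f\in W^{1,p}(\pO)$ is the boundary value of exactly one solution of $\cL_\e u=0$
with $\cN(\nabla u)\in L^p$, and $\|\cN(\nabla u)\|_p\le C\|\nabla_{tan}f\|_p$.

{\rm(b)} If $\sB=\sR$, each $f\in L^q(\pO)$ is the boundary value of exactly one solution of $\cL_\e^*w=0$
with $\cN(w)\in L^q$, and $\|\cN(w)\|_q\le C\|f\|_q$.

{\rm(c)} If $\sB=\sN$, each $g\in L^p(\pO)$ of mean zero is the conormal derivative of a solution of $\cL_\e u=0$
with $\cN(\nabla u)\in L^p$, unique up to constants, and $\|\cN(\nabla u)\|_p\le C\|g\|_p$.

In {\rm(a)} and {\rm(c)} the full gradient $\nabla u$ has nontangential limits a.e.
\end{thm}

Above the scale $\e$ no smoothness is needed, and only $\hA$ matters. Let
\[
\|g\|_{p;t}=\|g\|_p+\Big\|\Big(\fint_{B(\cdot,t)\cap\pO}|g|^2\,d\sigma\Big)^{1/2}\Big\|_p .
\]
For $p\ge2$ this is comparable to $\|g\|_p$.

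\begin{thm}\label{thm-large}
Let $A$ be measurable and satisfy \eqref{ell}--\eqref{sq}. Then $(\sB)_p$ holds for $\hA$ if and only if there is $C$ such that
\begin{equation}\label{large}
\|\cN_\e(\nabla u)\|_p\le C\|g\|_{p;\e}
\end{equation}
for all $0<\e\le1$ and all solutions $u\in H^1(\Omega)$ of $\cL_\e u=0$. Here $g=\nabla_{tan}u$ if $\sB=\sR$,
and $g=n\cdot A_\e\nabla u$ if $\sB=\sN$. If $(\sR)_p$ holds for $\hA$, the $H^1$ solutions of $\cL^*_\e w=0$ also satisfy
\begin{equation}\label{largeD}
\|\cN_\e(w)\|_q\le C\big\|\,|w|+\e|\nabla_{tan}w|\,\big\|_{q;\e}.
\end{equation}
\end{thm}

\begin{cor}\label{cor}
Assume \eqref{ell}--\eqref{dini}. Condition {\rm(ii)}, and with it the conclusions of the three theorems,
holds in each of the following cases, for some $\eta=\eta(d,m,\mu,\Omega)>0$.

{\rm(a)} $A^*=A$ and $\max\{1,\frac{2(d-1)}{d+1}-\eta\}<p<2+\eta$, for both problems.

{\rm(b)} $m=1$ and $1<p<2+\eta$; or $m=1$, $\Omega$ is convex and $1<p<\infty$.
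Here $A$ is arbitrary if $\sB=\sR$, and symmetric if $\sB=\sN$.

{\rm(c)} $\Omega$ is $C^1$ and $1<p<\infty$, for both problems, for all $m$, and without symmetry.
\end{cor}

The last theorem concerns the hypothesis \eqref{sq}. Let
\[
\Theta(R)=\sup_{Y\in\R^d}\ \inf_{|Z|\le R}\|A(\cdot+Y)-A(\cdot+Z)\|_{L^\infty(\R^d)}.
\]
For periodic $A$ this vanishes when $R$ is large.

\begin{thm}\label{thm-rate}
{\rm(a)} If $A$ satisfies \eqref{ell} and $\Theta(R)\to0$, then \eqref{hom} holds, after $\mu$ is decreased,
with $\omega(r)=C\{\Theta(r^{1/4})+r^{-1/4}\}$. In particular \eqref{sq} holds if $\int_1^\infty\Theta(R)^2\,dR/R<\infty$.

{\rm(b)} Let $m=1$ and let $\Omega=(0,d^{-1/2})^d$. There is a symmetric Lipschitz matrix $A$ satisfying \eqref{ell} and \eqref{hom},
with $\hA=I$ and $\omega(r)=C(\log 2r)^{-1/2}$, for which {\rm(ii)} holds and {\rm(i)} fails, for both problems and every $p$.
Hence the exponent $2$ in \eqref{sq} cannot be increased.
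\end{thm}

We compare these statements with earlier work.

\begin{remark}
Kenig and Shen \cite{KS2} proved the conclusions of Theorem \ref{thm-solve} for $p=2$ and for symmetric, periodic,
H\"older continuous $A$. For such $A$ the interior estimates of Avellaneda and Lin \cite{AL} bound the pointwise
nontangential maximal function by $C\cN$, uniformly in $\e$. So Corollary \ref{cor}(a) contains the solvability
and the maximal function estimates of \cite{KS2}, as well as the $L^p$ ranges announced there.
We do not assert the representation by layer potentials, which involves the exterior problems too.

For periodic coefficients, symmetric scalar equations were treated in \cite{KS1}, elasticity in \cite{GSS},
and systems in $C^{1,\alpha}$ domains in \cite{AL,KLS}. Shen \cite{S4} derived large-scale Rellich estimates from
convergence rates, in $L^2$ for Lipschitz domains and in $L^p$ for $C^1$ domains, and announced $L^p$ solvability in
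$C^1$ domains as a consequence. For almost periodic coefficients, Armstrong and Shen \cite{ASh} proved Lipschitz
estimates in $C^{1,\alpha}$ domains, and Zhuge \cite{Z} proved large-scale $L^2$ Rellich estimates in Lipschitz domains.
\end{remark}

\begin{remark}
The closest recent work is that of Shen and Zhuge \cite{SZ}, who introduced large-scale nontangential maximal functions.
They obtain large-scale and full-scale estimates in the ranges known for the Laplacian, in Lipschitz and $C^1$ domains,
and note that the large-scale estimates also hold in convex domains. Their operators are scalar, symmetric and periodic.
The proofs use harmonic measure and the difference operator of \cite{KS1}, so they depend on both the maximum principle
and exact periodicity. Theorems \ref{thm-main} and \ref{thm-large} need none of the three restrictions, and they give
a necessary and sufficient condition for each individual domain and exponent. In one respect \cite{SZ} is stronger
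in its setting: for $p<2$ its large-scale estimates have $\|g\|_p$ in place of $\|g\|_{p;\e}$.
\end{remark}

\begin{remark}
Symmetry cannot simply be deleted from the theorems of \cite{KS2}, because (ii) can fail for $p=2$.
This is a classical phenomenon at corners (cf.\ \cite{KMR}). For $M>1$ the complex operator
$M\partial_1^2+\partial_2^2+i(1-M)\partial_1\partial_2+\sum_{j>2}\partial_j^2$ is a real system with $m=2$ satisfying \eqref{ell}.
It annihilates $u=(x_1+iMx_2)^\alpha-(x_1-ix_2)^\alpha$. If $\alpha=2\pi i/(\log M+i\pi)$, then $u$ vanishes on the faces
$x_1=0$ and $x_2=0$ of the cube in Theorem \ref{thm-rate}. For large $M$ we have $0<\operatorname{Re}\alpha<1/2$.
Then $u\in H^1(\Omega)$ and $\nabla_{tan}u\in L^2$, but $\cN(\nabla u)\notin L^2$.
\end{remark}

The proofs use no Rellich identity. We regard $\cL_\e u=0$ as an equation for $\hA$ with source
$\dv((A_\e-\hA)\nabla u)$. On Whitney cubes much larger than $\e$ this source is small in a weak norm, and by \eqref{sq}
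its total contribution can be absorbed (Section 6). In the layer $\delta\le C\e$ it is not small.
The main step, carried out in Section 5, is to show that the solution operator of $\cL_\e$ is bounded in $L^p$ from this layer to itself.
For this we pass from $\hA$ to $A_\e$ by an iteration over scales, which loses a small power. The loss is paid for by a gain for the
adjoint problem, which Gehring's lemma provides in Section 4. Scales below $\e$ are treated in Sections 3 and 7.

Several ingredients are adapted from other sources. The iteration follows \cite{AL,ASm}. The weak smallness of $(A-\hA)\nabla u$
is a familiar measure of homogenization \cite{AKM,DGO}. Duality in tent spaces \cite{CMS,HR}, and its use for perturbations and
Poisson problems, appear in \cite{KP,AA,MPT,FL}. The square Dini threshold for pointwise perturbations goes back to \cite{FJK}.
The idea that homogenization on Whitney cubes may replace pointwise closeness of coefficients is found in \cite{DGQM},
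for scalar equations in a half-space. Coefficients are frozen in potentials as in \cite{MT,KS2}.

We close with some notation. For $x\in\pO$ let $D(x,r)=B(x,r)\cap\Omega$, $\Delta(x,r)=B(x,r)\cap\pO$, and
\[
[F]_r(x)=[F]_{B(x,r)},\qquad \{F\}_r(x)=r^{-d}\int_{D(x,r)}|F|.
\]
The Hardy--Littlewood maximal operator on $\pO$ is $\cM$, and $L^2_c$ is the space of $L^2$ functions with compact support in $\Omega$.
Constants may depend on $d,m,\mu,p,\omega,\tau$, on $\Omega$, and on the constants in the assumed estimates $(\sB)_p$.
They do not depend on $\e$ unless this is indicated.

\section{Preliminary estimates}

Let $V=H^1_0(\Omega)$ in case $\sR$ and $V=H^1(\Omega)$ in case $\sN$. A constant vector is \emph{admissible} if it belongs to $V$.
For $F,H\in L^2(\Omega)$, we say that $u\in H^1(\Omega)$ \emph{has data} $(F,H,b)$ for $A$ if
\[
\int_\Omega A\nabla u\cdot\nabla\psi=\int_\Omega(F\cdot\nabla\psi+H\cdot\psi)+\langle b,\psi\rangle\qquad\text{for }\psi\in V.
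\]
In case $\sR$ the last term is absent, we require $u=b\in H^{1/2}(\pO)$ on $\pO$, and we put $\dot b=\nabla_{tan}b$.
In case $\sN$ we take $b\in H^{-1/2}(\pO)$, require the right side to vanish on constants, and put $\dot b=b$.
By mollification in coordinate charts and Fatou's lemma, it suffices to check $(\sB)_p$ for data $(0,0,b)$ with $\dot b$ bounded.

A function $u\in H^1(O\cap\Omega)$ is a \emph{null solution} for $A$ in an open set $O\subset\R^d$ if $\phi u\in V$ and
$\int A\nabla u\cdot\nabla(\phi\psi)=0$ for all $\phi\in C_0^\infty(O)$ and $\psi\in V$.

Fix a large $K=K(\Omega)$. For $x\in\pO$ and $0<r\le C$ there is a Lipschitz domain $Z$, with controlled Lipschitz character,
such that $D(x,r)\subset Z\subset D(x,Kr)$. Hence, for a suitable constant $c$,
\begin{equation}\label{poin}
\|u-c\|_{L^s(D(x,r))}\le Cr\|\nabla u\|_{L^s(D(x,Kr))},\qquad s=1,2.
\end{equation}
One may take $c=0$ if $u$ vanishes on a fixed portion of $\Delta(x,r)$. In particular $c$ may be taken admissible for null solutions.

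We use two standard forms of Caccioppoli's inequality for a local solution with data $(F,H,b)$.
If $B$ is any ball of radius $r\le C$ and $b=0$ on $2B\cap\pO$, then
\begin{equation}\label{C1}
[u]_B+r[\nabla u]_B\le Cr^{-d}\int_{2B\cap\Omega}|u|+Cr\big[|F|+r|H|\big]_{2B}.
\end{equation}
For $x\in\pO$ and general $b$, after $K$ is enlarged,
\begin{equation}\label{C2}
[\nabla u]_r(x)\le C\{\nabla u\}_{Kr}(x)+C\big[|F|+r|H|\big]_{Kr}(x)+C\Big(\fint_{\Delta(x,Kr)}|\dot b|^2\Big)^{1/2}.
\end{equation}
Both require only \eqref{ell}. The $L^1$ mean in \eqref{C1} comes from the usual inequality by Sobolev's inequality,
interpolation and absorption. For \eqref{C2} one first subtracts a local extension of $b$ in case $\sR$,
or uses the trace inequality in case $\sN$, and then applies \eqref{poin} with $s=1$.

Let $\mathcal W_0$ be the family of maximal dyadic cubes $Q\subset\Omega$ with $\dist(Q,\pO)\ge10\diam Q$.
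For any cube $Q$, let $\ell_Q$ be its side, $x_Q$ a nearest point of $\pO$, and $\Delta_Q=\Delta(x_Q,\ell_Q)$.
For dyadic $t\in(0,1]$ let $\mathcal I_t=\{Q\in\mathcal W_0:\ell_Q>t\}$. Let $\mathcal D_t$ consist of the dyadic cubes of side $t$
that meet $\Omega$ and lie in no cube of $\mathcal I_t$. Put $\mathcal W_t=\mathcal I_t\cup\mathcal D_t$ and
$\Sigma_t=\Omega\cap\bigcup\mathcal D_t$. The layer $\Sigma_t$ lies between $\{\delta<t\}$ and $\{\delta<Ct\}$.
For $s\in\{1,2,\infty\}$ define
\[
\|F\|_{p,s,t}=\Big\|\Big(\sum_{Q\in\mathcal W_t}[F]_Q^s\one_{\Delta_Q}\Big)^{1/s}\Big\|_p,\qquad
|F|_{p,t}=\Big(\sum_{Q\in\mathcal D_t}t^{d-1}[F]_Q^p\Big)^{1/p}.
\]
The first norm is also defined for $t=0$, and we then write $\|F\|_{p,s}$. Inside such a norm, $\ell$ is the function equal to $\ell_Q$ on
$Q\in\mathcal W_t$. Note that $\|\one_{\Sigma_t}F\|_{p,s,t}\approx|F|_{p,t}$ for every $s$.

\begin{lemma}\label{tent}
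The following hold uniformly in $t$.

{\rm(a)} The norm $\|F\|_{p,s,t}$ changes by a bounded factor if each $\Delta_Q$ is dilated by a fixed factor, or if $[F]_Q$ is replaced by
the sum of $[F]_{Q'}$ over the cubes $Q'\in\mathcal W_t$ of comparable size within distance $C\ell_Q$.
In particular $\|F\|_{p,\infty,t}\approx\|\cN_tF\|_p$, and comparable values of $t$ give equivalent norms.

{\rm(b)} $\|F\|_{p,s,t}\approx\sup\{\int_\Omega F\cdot G:\|\ell G\|_{q,s',t}\le1\}$, where $G\in L^2$ may be taken to be supported in
finitely many cubes and to vanish where $F$ does.

{\rm(c)} For $r\le C$ we have $\{F\}_r(x)\le C\cM(\cN F)(x)$ and $\{F\}_r(x)\le Cr^{-(d-1)/p}\|\cN F\|_p$.

{\rm(d)} If $J\in L^2(\Omega)$ and $\dv J\in L^2_c$, then $\|n\cdot J\|_p\le C\|\cN J\|_p$.
If $u\in H^1(\Omega)$, then $\|\nabla_{tan}u\|_p\le C\|\cN(\nabla u)\|_p$.
\end{lemma}

\begin{proof}
For fixed $\lambda\ge1$ the map $(g_Q)\mapsto(\one_{\lambda\Delta_Q}\fint_{\Delta_Q}g_Q)$ is bounded on $L^p(\ell^s)$.
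This is the maximal theorem for $s=\infty$, the Fefferman--Stein inequality for $s=2$, and follows by duality for $s=1$. It gives (a).
Since $|Q|\approx\ell_Q\sigma(\Delta_Q)$, it also gives (b), by the duality of $L^p(\ell^s)$ and $L^q(\ell^{s'})$.
Summing over Whitney cubes shows that $\{F\}_r(x)\le C\fint_{\Delta(x,Cr)}\cN F$, whence (c).
For (d), let $\psi$ be Lipschitz. For small $t$ we have $\langle n\cdot J,\psi\rangle=\int J\cdot\nabla(\psi(1-\delta/t)_+)$.
Letting $t\to0$ bounds this by $C\int_{\pO}\cN(J)|\psi|$. Tangential derivatives are the normal traces of the divergence free
fields $e_i\partial_ju-e_j\partial_iu$.
\end{proof}

\section{Potentials and nearly constant coefficients}

For functions on $\R^d$ let $\cN^\sharp$ be the analogue of $\cN$ formed with the regions
$\{X\in\R^d:|X-x|<a\delta(X)\}$ and with full averages, so that both sides of $\pO$ are seen. Put
\[
\|W\|_\sharp=\|\cN^\sharp((1+\delta)W)\|_p .
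\]
Call $k$ a \emph{normalized kernel} if it is smooth off the origin, odd, homogeneous of degree $1-d$, and
$\|k\|_{C^{n_0}(S^{d-1})}\le1$, where $n_0=n_0(d)$ is large. We quote two facts, valid for $h\in L^s(\pO)$ and $1<s<\infty$.
First, $k*(h\,d\sigma)$ has nontangential limits a.e.\ from each side, and its nontangential maximal functions have $L^s$ norm at most
$C\|h\|_s$ (\cite{CMM}; see \cite{MT}). Second, it satisfies the area integral estimate
$\|\ell\,\nabla k*(h\,d\sigma)\|_{s,2}\le C\|h\|_s$ (see \cite{HMMM}).

\begin{lemma}\label{pot}
Let $k$ be normalized, $F,H\in L^2_c$, and $W=k*(h\,d\sigma+H+\dv F)$. Then
\[
\|W\|_\sharp\le C\big(\|h\|_p+\|\ell H\|_{p,1}+\|F\|_{p,2}\big).
\]
\end{lemma}

\begin{proof}
The weight $1+\delta$ is harmless, since $W$ decays like $\delta^{1-d}$ at infinity. We may assume $h=0$. Let
\[
\Lambda=\sum_{Q\in\mathcal W_0}\ell_Q[H]_Q\one_{\Delta_Q}+\Big(\sum_{Q\in\mathcal W_0}[F]^2_Q\one_{\Delta_Q}\Big)^{1/2}.
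\]
The function $W$ is smooth near $\pO$. Pair it with a function in $L^{s'}(\pO)$, and use Lemma \ref{tent}(b) and the two quoted facts. This gives
\begin{equation}\label{pot1}
\|W\|_{L^s(\pO)}\le C\|\Lambda\|_s,\qquad1<s<\infty.
\end{equation}
Also, for $x\in\pO$ and $\rho>0$, summation over cubes gives
\begin{equation}\label{pot2}
\int_{B(x,\rho)}\big(|H|+\rho^{-1}|F|\big)\le C\rho^{d-1}\cM\Lambda(x).
\end{equation}

Let $r=|X-x|<a\delta(X)$ and $B=B(X,\delta(X)/2)$. Write $W=W_1+W_2$, where $W_1$ is generated by the cubes that meet $B(x,4r)$.
By \eqref{pot2} and the bounds for the derivatives of $k$, the oscillation of $W_2$ on $B(x,2r)$ is at most $C\cM\Lambda(x)$.
Fix $1<s<p$. Average $W_2=W-W_1$ over $\Delta(x,r)$, and apply \eqref{pot1} to $W_1$. We find that
\[
\sup_B|W_2|\le C\cM(W|_{\pO})(x)+C\cM(\Lambda^s)(x)^{1/s}.
\]
The $L^2$ mean of $W_1$ on $B$ is at most $C\cM\Lambda(x)$. For the sources in $\frac32B$ this follows from the $L^2$ bounds for
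singular and fractional integrals, and for the other sources from \eqref{pot2}. The maximal theorem and \eqref{pot1} finish the proof.
\end{proof}

We say that $(\sB)_p^+$ holds for $A$ if solutions with data $(0,H,b)$, $H\in L^2_c$, satisfy
\[
\|\cN(\nabla u)\|_p\le C\big(\|\ell H\|_{p,1}+\|\dot b\|_p\big).
\]
For a constant matrix $E=(e_{ij})$, let $\Gamma_E$ be the fundamental solution of $-\dv(E\nabla)$. It is even and homogeneous of degree $2-d$.

\begin{lemma}\label{const}
If $(\sB)_p$ holds for a constant matrix $E$, then solutions for $E$ with data $(F,H,b)$, $F,H\in L^2_c$, satisfy
\[
\|\cN(\nabla u)\|_p\le C\big(\|F\|_{p,2}+\|\ell H\|_{p,1}+\|\dot b\|_p\big).
\]
In particular $(\sB)^+_p$ holds for $E$.
\end{lemma}

\begin{proof}
Let $w=\Gamma_E*(H-\dv F)$. Apply Lemma \ref{pot} and \eqref{pot1} to $\nabla w$, and $(\sB)_p$ to $u-w$.
\end{proof}

Every field $W=(W_1,\dots,W_d)\in L^2(\R^d)$ satisfies
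\[
-\dv(E\nabla W_l)=-\partial_l\dv(EW)-\partial_ie_{ij}(\partial_jW_l-\partial_lW_j).
\]
Hence $W=k_E*(\dv(EW),\curl W)$, where the entries of $k_E$ are combinations of first derivatives of $\Gamma_E$.
The map $E\mapsto k_E$ is Lipschitz into $C^j(S^{d-1})$ for every $j$ (see \cite[Section 2]{KS2}).
An expansion in spherical harmonics therefore gives normalized kernels $k^j$ with
\begin{equation}\label{sph}
k_E=\sum_jc_j(E)k^j,\qquad\sum_j\big(\sup|c_j|+\operatorname{Lip}(c_j)\big)\le C.
\end{equation}

\begin{lemma}\label{rep}
Let $A$ be Dini continuous and $W\in L^2(\R^d)$. Suppose that $\lambda=(\dv(AW),\curl W)$ is a compactly supported measure. Then for a.e.\ $X$,
\[
W(X)=(k_{A(X)}*\lambda)(X)+\mathcal RW(X),
\]
where $\mathcal R$ is an integral operator whose kernel is continuous off the diagonal and bounded by $C|A(X)-A(Y)||X-Y|^{-d}$.
\end{lemma}

\begin{proof}
For each $E$ we have $W=k_E*\lambda+\nabla\Gamma_E*\dv((A-E)W)$. After convolution with a mollifier this holds at every $X$ and for
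every $E$, so we may set $E=A(X)$. The mollified kernels are bounded by $C|X-Y|^{1-d}$ and $C|X-Y|^{-d}$. For a.e.\ $X$ the integrals
$\int|X-Y|^{1-d}d|\lambda|(Y)$ and $\int|A(X)-A(Y)||X-Y|^{-d}|W(Y)|\,dY$ are finite. We remove the mollifier by dominated convergence.
\end{proof}

For $\rho\le8$ the averaging operator $W\mapsto\fint_{B(\cdot,\rho)}|W|$ is bounded for $\|\cdot\|_\sharp$, uniformly in $\rho$.
Indeed, the weight varies by a bounded factor on such balls. If $|X-x|<a\delta(X)$, the $L^2$ mean of the average on
$B(X,\delta(X)/2)$ is at most $C\cM(\cN^\sharp W)(x)$. This follows from Minkowski's inequality if $\rho<\delta(X)/4$, and from the two-sided
form of Lemma \ref{tent}(c) otherwise. Summing over dyadic $\rho$, we see that for nondecreasing $\theta$ and $r\le2$, the operator with kernel
\begin{equation}\label{avg}
\theta(|X-Y|/r)\,|X-Y|^{-d}\,\one_{|X-Y|<4r}\quad\text{has norm at most}\quad C\int_0^8\theta(s)\frac{ds}s,
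\end{equation}
both for $\|\cdot\|_\sharp$ and on $L^2(\R^d)$.

\begin{thm}\label{pert}
Suppose that $(\sB)_p$ holds for a constant matrix $E$, with constant $C_0$. Let $x_0\in\pO$ and $0<r\le2$.
Suppose that $A=E$ outside $B(x_0,r)$ and $|A(X)-A(Y)|\le\theta(|X-Y|/r)$, with $\theta$ nondecreasing.
If $\eta=\int_0^8\theta(s)\,ds/s\le\eta_0$, then $(\sB)_p^+$ holds for $A$ with a constant $C$.
Here $\eta_0>0$ and $C$ depend only on $d,m,\mu,p,\Omega$ and $C_0$.
\end{thm}

\begin{proof}
Note that $|A-E|\le C\eta$. We first show that $\mathcal R$ has norm at most $C\eta$ on $L^2$ and for $\|\cdot\|_\sharp$.
The part $|X-Y|<4r$ of the kernel is covered by \eqref{avg}. The rest vanishes unless $X$ or $Y$ lies in $B(x_0,r)$, so it is bounded by
$C\eta r^{-d}e(X)e(Y)$, where $e=(1+|\cdot-x_0|/r)^{-d}$. It remains to observe that $\|e\|_{L^2}\le Cr^{d/2}$, $\|e\|_\sharp\le Cr^{(d-1)/p}$, and
\[
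r^{-d}\int e|W|\le C\sum_{j\ge0}\fint_{B(x_0,2^jr)}|W|\le Cr^{-(d-1)/p}\|W\|_\sharp .
\]
In the last step, the mean of $|W|$ on $B(x_0,\rho)$ is at most $C\rho^{-(d-1)/p}\|W\|_\sharp$ for $\rho\le1$, and at most
$C\rho^{-1}\|W\|_\sharp$ for $\rho\ge1$.

Let $u_0$ have data $(0,H,b)$ for $E$. Put $\fm=\|\ell H\|_{p,1}+\|\dot b\|_p$ and $W_0=\one_\Omega\nabla u_0$.
By Lemmas \ref{const} and \ref{tent}(d), $\|W_0\|_\sharp\le C\fm$ and
\[
\lambda:=(\dv(EW_0),\curl W_0)=h\,d\sigma-(H,0),\qquad\|h\|_p\le C\fm.
\]
Let $z\in\dot H^1(\R^d)$ solve $\dv(A\nabla z)=\dv((E-A)W_0)$, so that $\|\nabla z\|_{L^2}\le C\eta\|W_0\|_{L^2}$.
The field $W=W_0+\nabla z$ satisfies $(\dv(AW),\curl W)=\lambda$. Since $W_0=k_E*\lambda$, Lemma \ref{rep} gives
\[
(I-\mathcal R)\nabla z\,(X)=\big((k_{A(X)}-k_E)*\lambda\big)(X)+\mathcal RW_0(X).
\]
By \eqref{sph} and Lemma \ref{pot}, the right side has $\sharp$-norm at most $C\eta\fm$. For small $\eta$ the Neumann series for
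$(I-\mathcal R)^{-1}$ converges in both norms. Hence $\|\nabla z\|_\sharp\le C\eta\fm$.

In $\Omega$ the function $u_0+z$ has data $(0,H,b-b_1)$ for $A$. Here $b_1=-z$ in case $\sR$, and in case $\sN$ it is the normal trace
of the divergence free field $(E-A)\nabla u_0-A\nabla z$. Thus
\[
\|\dot b_1\|_p\le C\eta\fm,\qquad\|b_1\|_{H^{\pm1/2}(\pO)}\le C\eta\|\nabla u_0\|_{L^2(\Omega)}.
\]
Repeat the construction with data $(0,0,b_1)$, and so on. For small $\eta$ the resulting series converges in $H^1(\Omega)$
(modulo admissible constants) and in the seminorm $\|\cN(\nabla\,\cdot)\|_p$. Its sum is the solution with data $(0,H,b)$.
\end{proof}

\begin{remark}\label{compact}
Take $r=2$ and $A=E+\zeta(E'-E)$, where $\zeta$ is a cutoff equal to $1$ on $\Omega$. We see that $(\sB)_p$ holds, with a common constant, for
all constant matrices $E'$ near $E$. By compactness, the constants in condition (ii) are therefore bounded.
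\end{remark}

\section{Localization}

\begin{lemma}\label{loc}
Suppose that $(\sB)^+_p$ holds for $A$. Let $x\in\pO$ and $0<r\le1$.

{\rm(a)} If $v$ has data $(G,0,0)$ for $A^*$, with $G\in L^2_c$, then $\|\cN(v-c)\|_q\le C\|\ell G\|_{q,1}$ for some admissible $c$.

{\rm(b)} If $u$ is a null solution for $A$ in $B(x,5Kr)$, then
$\|\cN(\one_{D(x,r)}\nabla u)\|_p\le Cr^{(d-1)/p}\{\nabla u\}_{5Kr}(x)$.

{\rm(c)} If $v$ is a null solution for $A^*$ in $B(x,5r)$, then
$\|\cN(\one_{D(x,r)}v)\|_q\le Cr^{(d-1)/q}\{v\}_{5r}(x)$.
\end{lemma}

\begin{proof}
Let $H\in L^2_c$ be supported in $D(x,r)$. Then $\|H\|_{L^1}\le Cr^{(d-1)/q}\|\ell H\|_{p,1}$. Put $H'=H$ in case $\sR$.
In case $\sN$ put $H'=H-|B'|^{-1}\one_{B'}\int H$, where $B'$ is a ball of radius comparable to $r$ with $2B'\subset D(x,r)$.
In both cases $\|\ell H'\|_{p,1}\le C\|\ell H\|_{p,1}$, and $\int H'\cdot v=\int H\cdot(v-c)$ with $c=0$ or $c=\fint_{B'}v$.
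Let $u_H$ have data $(0,H',0)$ for $A$.

For (a) take $r=1$, so that $D(x,r)=\Omega$. Then
$\int H'\cdot v=\int G\cdot\nabla u_H\le C\|\ell G\|_{q,1}\|\ell H\|_{p,1}$, and Lemma \ref{tent}(b) applies.

Next let $\phi\in C_0^\infty(B(x,4r))$ equal $1$ on $B(x,3r)$, with $|\nabla\phi|\le C/r$. We have
\begin{equation}\label{comm}
\int A\nabla(\phi u)\cdot\nabla v-\int A\nabla u\cdot\nabla(\phi v)
=\int A(u\otimes\nabla\phi)\cdot\nabla v-\int A\nabla u\cdot(v\otimes\nabla\phi).
\end{equation}
If $u$ and $v$ are null solutions for $A$ and $A^*$ in $\{2r<|X-x|<5r\}$, then \eqref{C1} bounds the right side by
$Cr^{d-2}\{u\}_{5r}(x)\{v\}_{5r}(x)$.

For (b), normalize $u$ by \eqref{poin}. Let $G\in L_c^2$ be supported in $D(x,r)$, and let $v$ be as in (a), normalized so that $c=0$.
The left side of \eqref{comm} equals $\int G\cdot\nabla u$, and $\{v\}_{5r}(x)\le Cr^{-(d-1)/q}\|\ell G\|_{q,1}$. Duality gives (b).

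For (c), take $u=u_H$, normalized by \eqref{poin}, so that $\{u\}_{5r}(x)\le Cr^{1-(d-1)/p}\|\ell H\|_{p,1}$.
The left side of \eqref{comm} equals $-\int H'\cdot v$. Since $|c|\le C\{v\}_{5r}(x)$, duality gives (c).
\end{proof}

The positive number $\beta$ in the next lemma is what allows us to keep the exponent $p$ unchanged.

\begin{lemma}\label{decay}
Suppose that $(\sB)_p$ holds for a constant matrix $E$. There are $\beta,c\in(0,1)$ with the following property.
If $u$ and $v$ are null solutions for $E$ and $E^*$ in $B(x,r)$, where $x\in\pO$ and $r\le1$, then for $0<t\le cr$,
\[
\Big(\fint_{\Delta(x,cr)}[\nabla u]_t^p\Big)^{1/p}\le C[\nabla u]_r(x),\qquad
\Big(\fint_{\Delta(x,cr)}[\nabla v]_t^q\Big)^{1/q}\le C\Big(\frac rt\Big)^{1-\beta}[\nabla v]_r(x).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{const} we may use Lemma \ref{loc}. The first estimate follows from \eqref{C2}, Lemma \ref{tent}(c), and Lemma \ref{loc}(b) with radius $r/(5K)$.

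For the second let $r_1=r/K$. Subtract an admissible constant so that $\{v\}_{r_1}(x)\le Cr[\nabla v]_r(x)$, and put
\[
\Psi(y)=\sup_{s>0}\{\one_{D(x,r_1)}v\}_s(y).
\]
Let $\Delta=\Delta(y_0,\rho)$ with $B(y_0,10\rho)\subset B(x,r_1)$. On $\Delta$, the radii $s\ge\rho$ contribute at most $C\inf_\Delta\Psi$ to the supremum,
and the radii $s<\rho$ at most $C\cM\cN(\one_{D(y_0,2\rho)}v)$. As $\{v\}_{10\rho}(y_0)\le C\inf_\Delta\Psi$, Lemma \ref{loc}(c) gives
$(\fint_\Delta\Psi^q)^{1/q}\le C\fint_\Delta\Psi$. For $\Delta=\Delta(x,r_1/10)$ the same splitting bounds the left side by $C\{v\}_{r_1}(x)$.
By Gehring's lemma there is $q_1>q$ such that the $L^{q_1}$ mean of $\Psi$ on $\Delta(x,cr)$ obeys this last bound.
By \eqref{C1} we have $t[\nabla v]_t\le C\Psi$ there. This proves the first of the inequalities
\[
\Big(\fint_{\Delta(x,cr)}[\nabla v]_t^{q_1}\Big)^{1/q_1}\le C\,\frac rt\,[\nabla v]_r(x),\qquad
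\fint_{\Delta(x,cr)}[\nabla v]_t\le C\Big(\frac rt\Big)^{1/2}[\nabla v]_r(x).
\]
The second follows from Cauchy's inequality and Fubini's theorem. Since $1<q<q_1$, H\"older's inequality completes the proof.
\end{proof}

\section{Estimates on boundary layers}

In this section and the next, $A$ satisfies \eqref{ell}--\eqref{sq} and $(\sB)_p$ holds for $\hA$.
By rescaling, \eqref{hom} holds for $A_\e$ on balls of radius $r\ge\e$, with $\omega(r/\e)$ in place of $\omega(r)$.

\begin{lemma}\label{approx}
For each $\kappa>0$ there is $L$ with the following property. If $x\in\pO$, $L\e\le r\le1$ and $u$ is a null solution for $A_\e$ in $B(x,r)$,
then there is a null solution $\bar u$ for $\hA$ in $B(x,r/K)$ such that
\[
[\nabla\bar u]_{r/K}(x)\le C[\nabla u]_r(x),\qquad[u-\bar u]_{r/K}(x)\le\kappa r[\nabla u]_r(x),
\]
with $C$ independent of $\kappa$. The same holds for the adjoints.
\end{lemma}

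\begin{proof}
Choose a Lipschitz domain $Z$ with $D(x,r/K)\subset Z\subset D(x,r)$, and write $\|\cdot\|$ for the norm of $L^2(Z)$.
Let $V_Z=H^1_0(Z)$ in case $\sR$. In case $\sN$ let $V_Z$ consist of the functions in $H^1(Z)$ of mean zero. Define $w,\psi\in V_Z$ by
\[
\int_Z\hA\nabla w\cdot\nabla\phi=\int_Z(A_\e-\hA)\nabla u\cdot\nabla\phi,\qquad
\int_Z\hA\nabla\phi\cdot\nabla\psi=\int_Zw\cdot\phi\qquad(\phi\in V_Z).
\]
Then $\bar u=u+w$ is a null solution for $\hA$ in $B(x,r/K)$, $\|\nabla w\|\le C\|\nabla u\|$, and
\[
\|w\|^2=\int_Z(A_\e-\hA)\nabla u\cdot\nabla\psi .
\]
Let $s>0$ be small. By Meyers' estimate and H\"older's inequality, the $L^2$ norm of $\nabla\psi$ on $\{\dist(\cdot,\partial Z)<4sr\}$
is at most $Cs^{\alpha}r\|w\|$ for some $\alpha>0$. On the rest of $Z$ take a partition of unity $\varphi_j$, subordinate to balls $B_j$ of radius $sr$
whose doubles lie in $Z$ and have bounded overlap. The interior $H^2$ estimate gives
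$\sum_j(sr)^2\|\nabla(\varphi_j\nabla\psi)\|^2\le Cr^2\|w\|^2$. Applying \eqref{hom} on each $B_j$, we obtain
\[
\|w\|\le C\{s^\alpha+\omega(sr/\e)\}\,r\|\nabla u\|.
\]
Choose first $s$ and then $L$.
\end{proof}

\begin{lemma}\label{iter}
Let $\eta=\beta/4$, with $\beta$ given by Lemma \ref{decay} for $\hA$. Let $x\in\pO$ and $\e\le t\le r\le1$.
If $u$ and $v$ are null solutions for $A_\e$ and $A_\e^*$ in $B(x,4r)$, then
\begin{align*}
\Big(\fint_{\Delta(x,r)}[\nabla u]_t^p\Big)^{1/p}&\le C(r/t)^{\eta}[\nabla u]_{4r}(x),\\
\Big(\fint_{\Delta(x,r)}[\nabla v]_t^q\Big)^{1/q}&\le C(r/t)^{1-\beta+\eta}[\nabla v]_{4r}(x).
\end{align*}
\end{lemma}

\begin{proof}
Let $(w,s,\alpha)$ be $(u,p,0)$ or $(v,q,1-\beta)$. Let $\theta$ be small, and take $L\ge1/\theta$ from Lemma \ref{approx} with $\kappa=\theta^{1+d/2}$.
Suppose that $y\in\Delta(x,3r)$ and $L\e\le\rho\le r$, and let $\bar w$ approximate $w$ in $B(y,\rho/K)$.
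Apply \eqref{C1} to $w$ minus an admissible constant, and \eqref{poin} to $\bar w$. For $z\in\Delta(y,c\rho)$ this gives
\[
[\nabla w]_{\theta\rho}(z)\le C[\nabla\bar w]_{2K\theta\rho}(z)+\frac{C}{\theta\rho}[w-\bar w]_{2\theta\rho}(z)
\le C[\nabla\bar w]_{2K\theta\rho}(z)+C[\nabla w]_\rho(y).
\]
By Lemma \ref{decay}, $\fint_{\Delta(y,c\rho)}[\nabla w]^s_{\theta\rho}\le C\theta^{-\alpha s}[\nabla w]_\rho^s(y)$. Integration in $y$ yields
\[
\int_{\Delta(x,R)}[\nabla w]^s_{\theta\rho}\le C_*\theta^{-\alpha s}\int_{\Delta(x,R+\rho)}[\nabla w]_\rho^s\qquad\text{if }R+\rho\le3r,
\]
with $C_*$ independent of $\theta$. Fix $\theta\le1/2$ so that $C_*\le\theta^{-\eta s}$. Let $j\ge0$ be the first integer with $\theta^jr<Lt$.
Then $t\le\theta^jr<Lt$, so $[\nabla w]_t\le C[\nabla w]_{\theta^jr}$. Apply the last inequality with $\rho=\theta^{j-1}r,\dots,\theta r,r$, starting from $R=r$.
Finally use $[\nabla w]_r\le C[\nabla w]_{4r}(x)$ on $\Delta(x,3r)$.
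\end{proof}

Let $TF=\nabla u$, where $u$ has data $(F,0,0)$ for $A_\e$. The operator $T$ is bounded on $L^2(\Omega)$, and its adjoint $T^*$ is the
corresponding operator for $A^*_\e$.

\begin{thm}\label{layer}
Let $t\in[\e,1]$ be dyadic. If $F$ and $G$ are supported in $\Sigma_t$, then
\[
|TF|_{p,t}\le C|F|_{p,t},\qquad|T^*G|_{q,t}\le C|G|_{q,t}.
\]
\end{thm}

\begin{proof}
Both estimates are equivalent to $|\int TF\cdot G|\le Ct|F|_{p,t}|G|_{q,t}$. Expand the integral over pairs $(Q,Q')$ of cubes in $\mathcal D_t$,
and let $L$ be a large constant. The pairs with $\dist(Q,Q')\le Lt$ contribute at most $Ct^d[F]_Q[G]_{Q'}$ each, and their sum has the desired bound.

For any other pair take the largest dyadic $r\ge t$ for which the ancestors $I,I'$ of side $r$ satisfy $\dist(I,I')>Lr$.
Then $r\le1/L$ and $\dist(I,I')\le CLr$. In this way the remaining pairs are grouped into disjoint blocks $I\times I'$,
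and each dyadic cube occurs in a bounded number of blocks.

Fix a block. Let $B=B(x_I,C_1r)$ and $B'=B(x_{I'},C_1r)$. If $C_1$ is large, and then $L$ is large, these balls are disjoint and contain $I$ and $I'$.
Note that $[\,\cdot\,]_Q\le C[\,\cdot\,]_{Ct}(y)$ for $Q\in\mathcal D_t$ and $y\in\Delta_Q$. Since $T(\one_IF)$ is the gradient of a null solution in $B'$,
Lemma \ref{iter} gives
\[
|\one_{I'}T(\one_IF)|_{p,t}\le Cr^{\frac{d-1}p-\frac d2}(r/t)^\eta\|T(\one_IF)\|_{L^2(B'\cap\Omega)}.
\]
Let $G'$ be supported in $B'$, with $\|G'\|_{L^2}=1$. Then $T^*G'$ is the gradient of a null solution for $A^*_\e$ in $B$. By Lemma \ref{iter} again,
\[
\Big|\int T(\one_IF)\cdot G'\Big|\le t\,|\one_IF|_{p,t}|\one_IT^*G'|_{q,t}
\le Ct\,r^{\frac{d-1}q-\frac d2}(r/t)^{1-\beta+\eta}|\one_IF|_{p,t}.
\]
Together these show that the block contributes at most $Ct(t/r)^{\beta/2}|\one_IF|_{p,t}|\one_{I'}G|_{q,t}$.
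Sum over the blocks of side $r$ by H\"older's inequality, and then over dyadic $r\ge t$.
\end{proof}

\section{Solvability for large scales}

From now on we take $H=0$ in case $\sN$. For dyadic $t\in(0,1]$ write $\Sigma=\Sigma_t$ and
\[
\|F\|_{\cX}=\|F\|_{p,\infty,t},\quad\|F\|_{\cY}=\|F\|_{p,2,t},\quad
\|G\|_{\cX'}=\|\ell G\|_{q,1,t},\quad\|G\|_{\cY'}=\|\ell G\|_{q,2,t}.
\]
By Lemma \ref{tent}(b) the primed norms are dual to the unprimed ones. All four are finite on $L^2(\Omega)$, because $\mathcal W_t$ is finite.
The goal of this section is the following estimate.

\begin{thm}\label{LS}
Let $c_0>0$ and $c_0\min(\e,1)\le t\le1$. If $u$ has data $(F,H,b)$ for $A_\e$, then
\begin{equation}\label{LS1}
\|\nabla u\|_{\cX}\le C\big(\|F\|_{\cY}+\|\ell H\|_{p,1,t}+\|\dot b\|_{p;t}\big),
\end{equation}
where $C$ may depend on $c_0$.
\end{thm}

\begin{lemma}\label{LS0}
Estimate \eqref{LS1} holds for solutions for $\hA$, uniformly in dyadic $t\in(0,1]$.
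\end{lemma}

\begin{proof}
Suppose first that $F$ and $H$ vanish on $\Sigma$. Lemma \ref{const} bounds $\cN(\nabla u)$, and this takes care of the cubes in $\mathcal I_t$.
The cubes in $\mathcal D_t$ are then handled by \eqref{C2} and Lemma \ref{tent}(a),(c).

Next let the data be $(F,0,0)$, with $F$ supported in $\Sigma$. Theorem \ref{layer}, applied with $A=\hA$ and $\e=t$, bounds $\one_\Sigma\nabla u$.
Let $G$ vanish on $\Sigma$, and let $v$ have data $(G,0,0)$ for $\hA^*$. By Lemma \ref{loc}(a), \eqref{C1} and Lemma \ref{tent}(c),
we have $t|\nabla v|_{q,t}\le C\|G\|_{\cX'}$. Hence $\int G\cdot\nabla u=\int F\cdot\nabla v\le C|F|_{p,t}\|G\|_{\cX'}$, which bounds the rest of $\nabla u$.

Finally, in case $\sR$, let $H$ be supported in $\Sigma$. By \eqref{poin} and the Riesz theorem, for $Q\in\mathcal D_t$ we may write
$\int_QH\cdot\psi=\int F_Q\cdot\nabla\psi$ on $V$, where $F_Q$ is supported in $D(x_Q,Ct)$ and $\|F_Q\|_{L^2}\le Ct\|H\|_{L^2(Q)}$.
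Since $\|\sum F_Q\|_{\cY}\le C\|\ell H\|_{p,1,t}$, the previous cases apply.
\end{proof}

Let $\widehat T$ be the analogue of $T$ for $\hA$. For $t\ge\e$ put $\kappa=(\int_{t/\e}^\infty\omega(r)^2dr/r)^{1/2}$.
A point of $\pO$ lies in a bounded number of sets $\Delta_Q$ of each size. With Lemma \ref{LS0}, this gives
\begin{equation}\label{three}
\|F\|_{\cX}\le\|F\|_{\cY},\qquad\|\one_{\Omega\setminus\Sigma}\,\omega(\ell/\e)F\|_{\cY}\le C\kappa\|F\|_{\cX},\qquad
\|\widehat TF\|_{\cX}\le C\|F\|_{\cY}.
\end{equation}
By the \emph{dual form} of a statement we mean the result of replacing all matrices and operators by their adjoints, and
$(\cX,\cY,\cX',\cY')$ by $(\cY',\cX',\cY,\cX)$. The dual form of \eqref{three} holds by duality.

For $Q\in\mathcal I_t$ let $B_Q$ be the concentric ball of radius $\diam Q$, and let $U$ be the union of these balls.
Write $\Phi^\natural=|\Phi|+\one_U\ell|\nabla\Phi|$. If $\bar u$ has data $(\Psi,H,b)$ for $\hA$ or $\hA^*$, with $\Psi\in H^1_0(U)$,
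the interior $H^2$ estimate gives
\begin{equation}\label{H2}
[(\nabla\bar u)^\natural]_{B_Q}\le C\big[|\nabla\bar u|+\Psi^\natural+\ell|H|\big]_{2B_Q}.
\end{equation}

\begin{lemma}\label{absorb}
Let $t\ge\e$. For $F\in L^2(\Omega)$ and $\Phi\in L^2(\Omega)\cap H^1(U)$,
\begin{equation}\label{bil}
\Big|\int_\Omega(A_\e-\hA)TF\cdot\Phi\Big|\le C\big(\kappa\|TF\|_{\cX}+\|F\|_{\cY}+\|\one_\Sigma TF\|_{\cY}\big)\|\Phi^\natural\|_{\cY'}.
\end{equation}
There is $\kappa_0>0$, independent of $t$ and $\e$, such that if $\kappa\le\kappa_0$, then
\begin{equation}\label{apriori}
\|TF\|_{\cX}\le C\big(\|F\|_{\cY}+\|\one_\Sigma TF\|_{\cY}\big).
\end{equation}
The dual forms of both estimates also hold.
\end{lemma}

\begin{proof}
Let $TF=\nabla w$. Choose $\varphi_Q\in C_0^\infty(B_Q)$ with $|\varphi_Q|+\ell_Q|\nabla\varphi_Q|\le C$ and $\sum\varphi_Q=1$ on $\Omega\setminus\Sigma$.
On $B_Q$ we have $w=w'+w''$, where $\cL_\e w'=0$, $w''\in H_0^1(B_Q)$ and $[\nabla w'']_{B_Q}\le C[F]_{B_Q}$.
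Apply \eqref{hom} to $w'$ and $\varphi_Q\Phi$. The left side of \eqref{bil} is then at most
\[
C\sum_{Q\in\mathcal I_t}|Q|\big(\omega(\ell_Q/\e)[\nabla w]_{B_Q}+[F]_{B_Q}\big)[\Phi^\natural]_{B_Q}+C\int_\Sigma|\nabla w||\Phi|.
\]
Now \eqref{bil} follows from Lemma \ref{tent}(a),(b) and \eqref{three}.

For \eqref{apriori}, let $w_Q$ be the mean of $w$ on $B_Q$. Solve the divergence equation in $H^1_0(B_Q)$ with right side a multiple of $w-w_Q$.
This gives $\Psi_Q\in H^1_0(B_Q)$ with
\[
[\Psi_Q^\natural]_{B_Q}\le C,\qquad\fint_{B_Q}\nabla w\cdot\Psi_Q=\ell_Q^{-1}[w-w_Q]_{B_Q}.
\]
By Caccioppoli's inequality, $[\nabla w]_Q\le C\fint_{B_Q}\nabla w\cdot\Psi_Q+C[F]_{B_Q}$. By duality there are $a_Q\ge0$, $Q\in\mathcal I_t$, such that
$\|\sum a_Q\one_Q\|_{\cX'}\le1$ and $\|\one_{\Omega\setminus\Sigma}\nabla w\|_{\cX}\le C\sum a_Q|Q|[\nabla w]_Q$.
The field $\Psi=\sum a_Q\Psi_Q$ satisfies $\|\Psi^\natural\|_{\cX'}\le C$ and
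\[
\|\nabla w\|_{\cX}\le C\int\nabla w\cdot\Psi+C\|F\|_{\cY}+\|\one_\Sigma\nabla w\|_{\cY}.
\]
Let $\Phi=\widehat T^*\Psi$. The dual form of \eqref{three}, together with \eqref{H2}, gives $\|\Phi^\natural\|_{\cY'}\le C$.
As $w\in V$ and $\Phi$ is the gradient of an element of $V$,
\[
\int\nabla w\cdot\Psi=\int\hA\nabla w\cdot\Phi=\int F\cdot\Phi-\int(A_\e-\hA)\nabla w\cdot\Phi .
\]
Apply \eqref{bil} and absorb the finite term $C\kappa\|\nabla w\|_{\cX}$.
The only properties of the norms that we used are Lemma \ref{tent} and the two forms of \eqref{three}. So the same proof gives the dual forms.
\end{proof}

\noindent{\bf Proof of Theorem \ref{LS}.}
If $t$ is comparable to $1$, then \eqref{LS1} is the energy estimate. Otherwise we may multiply $t$ by a fixed power of $2$.
By \eqref{sq} we may thus assume that $t\ge\e$ and $\kappa\le\kappa_0$.

Let $G$ be supported in $\Sigma$. Theorem \ref{layer} gives $\|\one_\Sigma T^*G\|_{\cX'}\le C\|G\|_{\cX'}$.
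The dual form of \eqref{apriori} then gives $\|T^*G\|_{\cY'}\le C\|G\|_{\cX'}$. By duality, $\|\one_\Sigma TF\|_{\cX}\le C\|F\|_{\cY}$ for
\emph{every} $F$. The norms $\cX$ and $\cY$ are equivalent for functions supported in $\Sigma$. Hence \eqref{apriori} and duality yield
\begin{equation}\label{Tbound}
\|TF\|_{\cX}\le C\|F\|_{\cY},\qquad\|T^*G\|_{\cY'}\le C\|G\|_{\cX'}\qquad\text{for all }F,G\in L^2(\Omega).
\end{equation}

It remains to treat data $(0,H,b)$. Let $u$ and $\bar u$ have these data for $A_\e$ and $\hA$.
By Lemma \ref{LS0} and \eqref{H2}, $\|(\nabla\bar u)^\natural\|_{\cX}$ is bounded by the right side of \eqref{LS1}. Since $u-\bar u\in V$,
\[
\int G\cdot\nabla(u-\bar u)=\int A_\e\nabla(u-\bar u)\cdot T^*G=-\int(A_\e^*-\hA^*)T^*G\cdot\nabla\bar u .
\]
By the dual form of \eqref{bil} and by \eqref{Tbound}, this is at most $C\|G\|_{\cX'}\|(\nabla\bar u)^\natural\|_{\cX}$. \qed

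\section{Solvability for small scales}

\begin{thm}\label{full}
Assume \eqref{ell}--\eqref{dini} and condition {\rm(ii)}. Let $\e>0$ and let $u$ have data $(0,H,b)$ for $A_\e$,
where $H\in L^2_c$, and $H=0$ in case $\sN$. Then
\[
\|\cN(\nabla u)\|_p\le C\fm,\qquad\text{where }\fm=\|\ell H\|_{p,1}+\|\dot b\|_p.
\]
\end{thm}

\begin{proof}
Let $r$ be a dyadic number comparable to $c\min(\e,1)$, and let $\{x_i\}$ be a maximal $r$-separated subset of $\pO$. Put $B_i=B(x_i,25Kr)$ and
\[
A^i=A_\e(x_i)+\chi_i\,(A_\e-A_\e(x_i)),
\]
where $\chi_i$ is a cutoff supported in $2B_i$ and equal to $1$ on $B_i$. With $R=50Kr$ we have $|A^i(X)-A^i(Y)|\le\theta(|X-Y|/R)$, where
$\theta(s)=\tau(sR/\e)+Cs\,\tau(R/\e)$. By \eqref{dini}, Theorem \ref{pert} and Remark \ref{compact}, we can fix $c$ so small that
$(\sB)^+_p$ holds for all $A^i$, uniformly in $i$ and $\e$.

\medskip\noindent{\it Step One: removal of the fine part of the data.}
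Let $\phi_i\ge0$ be a partition of unity on $\pO$, with $\phi_i$ supported in $\Delta(x_i,2r)$, $|\nabla\phi_i|\le C/r$ and $\int\phi_i\approx r^{d-1}$. Put
\[
c_i=\frac{\int\phi_ib}{\int\phi_i},\qquad b_i=\phi_i(b-c_i),\qquad b'=\sum c_i\phi_i .
\]
Assign each Whitney cube that meets $\{\delta<r/2\}$ to one ball $B(x_i,2r)$ containing it. Let $H_i$ be the restriction of $H$ to the cubes
assigned to $i$, and let $H'=H-\sum H_i$. Put $\fm_i=\|\ell H_i\|_{p,1}+\|\dot b_i\|_p$.
We have $|\dot b'(x)|\le C\fint_{\Delta(x,Cr)}|\dot b|$ and $\|\dot b_i\|_p\le C\|\dot b\|_{L^p(\Delta(x_i,Cr))}$,
using Poincar\'e's inequality on $\pO$ in case $\sR$. Hence
\[
\Big(\sum\fm_i^p\Big)^{1/p}+\|\ell H'\|_{p,1,r}+\|\dot b'\|_{p;r}\le C\fm .
\]

Let $u_i$ have data $(0,H_i,b_i)$ for $A^i$. It is a null solution outside $\overline{B(x_i,2r)}$.
By $(\sB)_p^+$, Lemma \ref{tent}(c) and \eqref{poin}, after subtraction of an admissible constant,
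\begin{equation}\label{ui}
\{\nabla u_i\}_{5r}(x_i)+r^{-1}\{u_i\}_{5r}(x_i)\le Cr^{-(d-1)/p}\fm_i .
\end{equation}
Let $\zeta_i\in C_0^\infty(B(x_i,4r))$ equal $1$ on $B(x_i,3r)$, with $|\nabla\zeta_i|\le C/r$. For $\psi\in V$,
\[
\int A_\e\nabla(\zeta_iu_i)\cdot\nabla\psi=\int A^i\nabla u_i\cdot\nabla(\zeta_i\psi)+\lambda_i(\psi),
\]
where
\[
\lambda_i(\psi)=\int A_\e(u_i\otimes\nabla\zeta_i)\cdot\nabla\psi-\int A_\e\nabla u_i\cdot(\psi\otimes\nabla\zeta_i).
\]
Since $\int b_i=0$, the first identity shows that $\lambda_i$ vanishes on admissible constants.
By \eqref{C1} on the support of $\nabla\zeta_i$, together with \eqref{ui} and \eqref{poin},
\[
|\lambda_i(\psi)|\le Cr^{\frac d2-\frac{d-1}p}\fm_i\|\nabla\psi\|_{L^2(D(x_i,4Kr))}.
\]
Thus $\lambda_i(\psi)=\int F_i\cdot\nabla\psi$, with $F_i$ supported in $D(x_i,4Kr)$ and $\|\sum F_i\|_{p,2,r}\le C(\sum\fm_i^p)^{1/p}$.

The function $u'=u-\sum\zeta_iu_i$ has data $(-\sum F_i,H',b')$ for $A_\e$. Theorem \ref{LS} with $t=r$ gives $\|\nabla u'\|_{p,\infty,r}\le C\fm$.
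In view of \eqref{ui}, and since $u=u'$ where $\delta>4r$, we obtain
\begin{equation}\label{coarse}
\|\cN(\one_{\{\delta>4r\}}\nabla u)\|_p^p+\sum_ir^{d-1}\{\nabla u\}^p_{25Kr}(x_i)\le C\fm^p .
\end{equation}

\noindent{\it Step Two: the region $\delta\le4r$.}
Let $w_i$ have data $(0,\one_{B_i}H,\tilde b_i)$ for $A^i$. In case $\sR$ we take $\tilde b_i=\chi_i(b-c_i)$. In case $\sN$ we take $\tilde b_i$ to be $\chi_ib$,
corrected to have mean zero by a multiple of a Lipschitz bump at scale $r$ supported in $\pO\cap(4B_i\setminus2B_i)$.
By $(\sB)_p^+$ and bounded overlap, $\sum\|\cN(\nabla w_i)\|_p^p\le C\fm^p$.
The function $u-w_i-c_i$ is a null solution for $A^i$ in $B_i$. Lemma \ref{loc}(b), with radius $5r$, and Lemma \ref{tent}(c) give
\[
\|\cN(\one_{D(x_i,5r)}\nabla u)\|_p\le C\|\cN(\nabla w_i)\|_p+Cr^{(d-1)/p}\{\nabla u\}_{25Kr}(x_i).
\]
The sets $D(x_i,5r)$ cover $\{\delta\le4r\}$, and the supports of the functions on the left have bounded overlap.
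Sum the $p$-th powers and use \eqref{coarse}.
\end{proof}

\section{The square Dini condition}

\noindent{\bf Proof of Theorem \ref{thm-rate}(a).}
We use approximate correctors, as in \cite{S3}. The matrix $A$ is almost periodic in the sense of Besicovitch, so it has a constant elliptic
homogenized matrix $\hA$, and that of $A^*$ is $\hA^*$ (see \cite{JKO}). Given $r\ge1$, put
\[
R=r^{1/4},\qquad s=R^2,\qquad L=R^3,\qquad\theta=\Theta(R)+R^{-1}.
\]
Let $\|f\|_*=\sup_X(\fint_{B(X,L)}|f|^2)^{1/2}$. If $\|f\|_*<\infty$, the equation $L^{-2}\chi-\dv(A^*\nabla\chi)=\dv f$ has a unique uniformly
locally $H^1$ solution, and $\|\nabla\chi\|_*+L^{-1}\|\chi\|_*\le C\|f\|_*$. This is the energy estimate with an exponential weight (see \cite{S3}).
For $|\xi|=1$ take $f=A^*\xi$, and put $J=A^*(\xi+\nabla\chi)$, so that $\dv J=L^{-2}\chi$.
Let $J_s$ be the convolution of $J$ with an even mollifier supported in $B(0,s/2)$.

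Given $Y$, choose $|Z|\le R$ with $\|A(\cdot+Y)-A(\cdot+Z)\|_{L^\infty}\le\theta$. Compare the translates by $Y$ and $Z$ using the estimate above.
Compare the translates by $Z$ and $0$ using $\|\nabla\chi\|_*\le C$ and $\|\nabla J_s\|_*\le C/s$. We obtain
\[
L^{-1}\|\chi(\cdot+Y)-\chi\|_*+\|J_s(\cdot+Y)-J_s\|_*\le C\theta .
\]
Average in $Y$ against mollifiers whose scale tends to infinity. The averages of $\chi=L^2\dv J$ tend to zero.
Along a subsequence those of $J_s$ tend locally uniformly to a constant $E^*\xi$, linear in $\xi$. Hence
\begin{equation}\label{corr}
L^{-1}\|\chi\|_*+\|J_s-E^*\xi\|_*\le C\theta .
\end{equation}

Let $\dv(A\nabla u)=0$ in a ball $B'$ of radius $L$, with $\int_{B'}u=0$. Let $\varphi\in C_0^\infty(\frac12B')$ satisfy $|\nabla^j\varphi|\le CL^{-j}$ for $j\le2$.
With $g=u\otimes\nabla\varphi$, the equations for $u$ and $\chi$ give
\[
\int\varphi(A-E)\nabla u\cdot\xi=-\int g\cdot(J-E^*\xi)-L^{-2}\int\varphi\,u\cdot\chi+\int A\nabla u\cdot(\chi\otimes\nabla\varphi).
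\]
We have $\|g\|_{L^2}+L\|\nabla g\|_{L^2}\le C\|\nabla u\|_{L^2(B')}$. So replacing $J$ by $J_s$ causes an error of at most $C(s/L)L^{d/2}\|\nabla u\|_{L^2(B')}$.
By \eqref{corr}, the whole expression is bounded by $C\theta L^{d/2}\|\nabla u\|_{L^2(B')}$.

Now let $B$ have radius $\rho\ge L$, and let $\Phi\in H_0^1(B)$. Take a partition of unity $\varphi_j$ of the above kind, with balls $B'_j$ of bounded overlap.
Let $\xi_j=\fint_{B_j'}\Phi$ if $B_j'\subset B$, and $\xi_j=0$ otherwise. By Poincar\'e's inequality,
$\|\Phi-\sum\varphi_j\xi_j\|_{L^2}\le CL\|\nabla\Phi\|_{L^2}$ and $\sum L^d|\xi_j|^2\le C\rho^2\|\nabla\Phi\|^2_{L^2}$.
It follows that \eqref{hom} holds on $B$, with $E$ in place of $\hA$ and $C(\theta+L/\rho)$ in place of $\omega(\rho)$.
Apply this on $B(0,\rho)$ to solutions with affine boundary values, rescale, and let $\rho\to\infty$.
The weak convergence of gradients and fluxes gives $|\hA-E|\le C\theta$. Finally take $\rho=r$. The same argument applies to $A^*$. \qed

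\medskip\noindent{\bf Proof of Theorem \ref{thm-rate}(b).}
We transplant to large scales the construction of singular elliptic measures by the Beurling--Ahlfors extension \cite{CFK,FJK},
using a product of the type introduced by Kahane \cite{Ka}.
Let $S$ be the $1$-periodic function with values $0,1,-1,0$ on the four quarters of $[0,1)$. For a small $\eta>0$ and $k\ge0$ put
\[
a_k=\eta(k+1)^{-1/2},\qquad P_k(x)=\prod_{j\ge k}\big(1+a_jS(4^{-j}x)\big),\quad x\in\R .
\]
The product is locally finite, and the $j$-th factor jumps only on $4^{j-1}\mathbb Z\setminus4^j\mathbb Z$. At most one factor jumps at each point,
so $P_k(x')=P_k(x)(1+O(a_k))$ for $|x-x'|\le C4^k$. Moreover $|P_j-P_{j+1}|\le a_jP_{j+1}$, and $P_j-P_{j+1}$ has mean zero on each $4$-adic interval of length $4^j$.
Let $\psi$ be supported in $[-C4^k,C4^k]$, with $|\psi'|\le C4^{-2k}$. For $j<k$ it follows that $|\psi*(P_j-P_{j+1})|\le Ca_j4^{j-k}P_k$. Summing, we get
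\begin{equation}\label{kah}
\psi*P_0=P_k\Big(\int\psi+O(a_k)\Big).
\end{equation}

Let $\phi$ be an even mollifier, $w=\phi*P_0$ and $h'=w$. On $\R^2$ define
\[
u_1(x,y)=\int h(x-yz)\phi(z)\,dz,\qquad u_2(x,y)=y\int w(x-yz)\phi(z)\,dz .
\]
The entries of the Jacobian matrix $\mathbf J$ of $(u_1,u_2)$ are $\int w(x-yz)\psi(z)dz$ with $\psi=\phi,\,-z\phi,\,\phi',\,-z\phi'$.
These four functions have integrals $1,0,0,1$. By \eqref{kah}, if $4^k\le1+|y|<4^{k+1}$, then
\[
\mathbf J=P_k(x)(I+O(a_k)),\qquad|\nabla\mathbf J|\le CP_k(x).
\]
Let $(x,y)$ be the first two coordinates of $\R^d$, and let $A=\operatorname{diag}\big((\det\mathbf J)(\mathbf J^T\mathbf J)^{-1},I_{d-2}\big)$.
For small $\eta$ this matrix is elliptic, symmetric and Lipschitz, and $|A-I|\le C(\log(2+|y|))^{-1/2}$.
If $B$ has radius $r$ and $\Phi\in H_0^1(B)$, the $L^2$ norm of $\Phi$ on $\{|y|<\sqrt r\}$ is at most $Cr^{3/4}\|\nabla\Phi\|_{L^2}$.
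Cauchy's inequality now gives \eqref{hom} with $\hA=I$ and $\omega(r)=C(\log2r)^{-1/2}$.
Condition (ii) holds for all $p$, because $(\sR)_p$ and $(\sN)_p$ hold for the Laplacian in convex domains \cite{MMY,GS}.

We have $A\nabla u_1=(\partial_yu_2,-\partial_xu_2,0)$ and $A\nabla u_2=(-\partial_yu_1,\partial_xu_1,0)$. Thus $u_1$ and $u_2$ are solutions.
On $\{y=0\}$, the function $u_2$ and the conormal derivative of $u_1$ vanish. Consider the cube $(0,4^l)^d$. For $k\le l$,
\[
\fint_0^{4^l}P_k^p\,dx=\prod_{j=k}^l\int_0^1(1+a_jS)^p,\qquad\text{and}\qquad\int_0^1(1+a_jS)^p-1\approx a_j^2 .
\]
This product is at most $C(l-k+1)^C$, and for $k=0$ it tends to infinity with $l$.
On the faces $x=0$, $x=4^l$ and $y=4^l$ we have $|\mathbf J|\le C$. On the faces normal to the other $d-2$ axes, the mean of $|\mathbf J|^p$ is at most
$C\sum_{k\le l}4^{k-l}(l-k+1)^C\le C$. So the $L^p$ means of $n\cdot A\nabla u_1$ and $\nabla_{tan}u_2$ over the boundary of the cube stay bounded.
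On the face $y=0$, however, $|\nabla u_1|\approx|\nabla u_2|\approx P_0$, whose $L^p$ mean is unbounded. After rescaling to $\Omega$, this contradicts (i). \qed

\section{Proof of Theorems \ref{thm-main}--\ref{thm-large} and Corollary \ref{cor}}

\noindent{\bf Proof of Theorems \ref{thm-main} and \ref{thm-large}.}
The hypotheses are invariant under translations of $A$. So Theorem \ref{full} shows that (ii) implies (i).
Theorem \ref{LS} with $t\approx\e$ gives \eqref{large}.

For \eqref{largeD}, extend $f=w|_{\pO}$ in each coordinate chart to be constant in the vertical direction, and cut off at height comparable to $t\approx\e$.
This gives an extension $\tilde f$ supported in $\Sigma_t$, with $|\tilde f|_{q,t}+t|\nabla\tilde f|_{q,t}$ bounded by the right side of \eqref{largeD}.
If $u$ has data $(0,H,0)$ for $A_\e$, then by Theorem \ref{LS},
\[
\int H\cdot(w-\tilde f)=-\int A_\e\nabla u\cdot\nabla\tilde f\le C\|\ell H\|_{p,1,t}\;t|\nabla\tilde f|_{q,t}.
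\]
Lemma \ref{tent}(b) yields \eqref{largeD}.

For the converse statements, fix $b$ with $\dot b$ bounded, and let $u_\e$ have data $(0,0,b)$ for $A_\e$.
The fields $(A_\e-\hA)\nabla u_\e$ are bounded in $L^2(\Omega)$, and by \eqref{hom} they tend weakly to zero as $\e\to0$.
Hence $\nabla u_\e$ converges weakly to $\nabla\bar u$, where $\bar u$ has the same data for $\hA$.
Pointwise on $\pO$, $\cN(\nabla\bar u)$ is bounded by the lower limit of $\cN(\nabla u_\e)$, and also by that of $\cN_\e(\nabla u_\e)$.
Moreover $\|\dot b\|_{p;\e}\to2\|\dot b\|_p$. By Fatou's lemma, either (i) or \eqref{large} implies $(\sB)_p$ for $\hA$.
If $E=\lim A(Y_j)$ and $\e_j\to\infty$, then $A(Y_j+\cdot/\e_j)\to E$ uniformly on $\Omega$. The same argument shows that (i) implies $(\sB)_p$ for $E$. \qed

\medskip\noindent{\bf Proof of Theorem \ref{thm-solve}.}
Fix $\e$. By \eqref{dini}, solutions satisfy interior $C^1$ estimates (see \cite{Li}). So their pointwise nontangential maximal functions are
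bounded by $C_\e\cN$. We use this only for qualitative purposes.

{\it Existence in {\rm(a)} and {\rm(c)}.} First let $\dot b$ be bounded, and let $u$ be the $H^1$ solution. It satisfies the estimate by Theorem \ref{full}.
By Lemma \ref{tent}(d), Lemma \ref{rep} applies to $A_\e$ and $W=\one_\Omega\nabla u$, with $\lambda=h\,d\sigma$ and $h\in L^p$.
The term $k_{A_\e(X)}*\lambda$ has nontangential limits a.e., by \eqref{sph}. Split the kernel of $\mathcal R$ by a continuous cutoff at $|X-Y|\approx s$.
The outer part of $\mathcal RW$ is continuous on $\overline\Omega$. By \eqref{avg}, the $\sharp$-norm of the inner part tends to zero with $s$.
Hence for a.e.\ $x$ there is $\xi$ such that $[\nabla u-\xi]_{B(X,\delta(X)/2)}\to0$ as $X\to x$ nontangentially.
The interior estimate for $u-\xi X$ turns this into pointwise convergence. Approximation of $\Omega$ by subdomains identifies the nontangential data with the weak data.
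For general data we pass to the limit, using the estimate for differences.

{\it Uniqueness in {\rm(a)} and {\rm(c)}.} Suppose that $\cN(\nabla u)\in L^p$ and the data vanish. Then $u\in W^{1,1}(\Omega)$, its trace is zero in case $\sR$,
and $\int A_\e\nabla u\cdot\nabla\psi=0$ for all Lipschitz $\psi\in V$. Let $v$ have data $(G,0,0)$ for $A_\e^*$, with $G\in C_0^\infty(\Omega)$.
Lemma \ref{loc}(c), applied on small balls to the matrices $A^i$ of Section 7, shows that $\cN v\in L^q$.
The functions $e_t=t[\nabla v]_{Ct}$ tend to zero in $L^2(\pO)$ as $t\to0$. By \eqref{C1} they are dominated by $C\cM(\cN v)$ for small $t$. So $e_t\to0$ in $L^q$.

Take cutoffs $\phi_i\in C_0^\infty(B(y_i,3t))$, $y_i\in\pO$, with bounded overlap, $|\nabla\phi_i|\le C/t$, and $\sum\phi_i=1$ on $\{\delta<t\}$.
For $z=u$ or $v$ let $z_t=z-\sum\phi_i(z-c_i)$, where $c_i$ is an admissible constant given by \eqref{poin} on $D(y_i,4t)$.
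Then $z_t$ is a Lipschitz element of $V$. By \eqref{poin} and the interior estimates, $|\nabla z_t|\le C_\e\{\nabla z\}_{Ct}(x)$ on $D(x,4t)$. For small $t$,
\[
\int G\cdot\nabla u=\int\big(A_\e\nabla u_t\cdot\nabla v-A_\e\nabla u\cdot\nabla v_t\big).
\]
The integrand on the right vanishes where $\delta>3t$. So the integral is at most $C_\e\|\cN(\nabla u)\|_p\|e_t\|_q$, which tends to zero. Thus $\nabla u=0$.

{\it Part {\rm(b)}.} Let $u$ have data $(0,H,0)$ for $A_\e$, with $H\in L^2_c$. If $f$ is Lipschitz and $w$ is the $H^1$ solution, then
Theorem \ref{full} and Lemma \ref{tent}(d) give
\[
\int_\Omega H\cdot w=-\int_{\pO}(n\cdot A_\e\nabla u)\cdot f\,d\sigma\le C\|\ell H\|_{p,1}\|f\|_q .
\]
Hence $\|\cN w\|_q\le C\|f\|_q$. If $\tilde f$ is a Lipschitz extension of $f$, Hardy's inequality shows that $\|w-\tilde f\|_{2,2}<\infty$.
With the interior estimates, this implies that $w\to f$ nontangentially a.e. General $f$ are handled by density.

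Finally suppose that $\cL_\e^*w=0$, $\cN w\in L^q$ and $w\to0$ nontangentially a.e. Use \eqref{comm} with $v=w$ and with a cutoff $\phi$ that vanishes
for $\delta<t$ and equals $1$ for $\delta>2t$. By \eqref{C1}, \eqref{poin} and Lemma \ref{tent}(c), for small $t$,
\[
\Big|\int H\cdot w\Big|\le C\|\cN(\nabla u)\|_p\,\|\cN(\one_{\{\delta<4t\}}w)\|_q .
\]
The right side tends to zero by dominated convergence. So $w=0$. \qed

\medskip\noindent{\bf Proof of Corollary \ref{cor}.}
We must check $(\sB)_p$ for constant matrices. If $A^*=A$, then $\hA^*=\hA$, as one sees by applying both forms of \eqref{hom} to solutions with affine
boundary values on large balls. In all the results quoted below, the solution with bounded $\dot b$ has $\cN(\nabla u)\in L^2$, and so it is the $H^1$ solution.

For symmetric constant systems the range in (a) is known. See \cite{DKV,Gao} for $p$ near $2$, \cite{DK2} for $d=3$, and \cite{S1,S2,KiS} for $d\ge4$.
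If $m=1$, a constant coefficient equation depends only on the symmetric part of the matrix, and a linear change of variables turns it into Laplace's equation.
Thus (b) follows from \cite{V,DK1} for Lipschitz domains and from \cite{MMY,GS} for convex domains.

For (c) we include the classical Fredholm argument, since $E$ need not be symmetric.
Let $\mathcal Sg=\Gamma_E*(g\,d\sigma)$, and let $\mathcal Kg$ be its interior conormal derivative.
On a hyperplane, $\nabla_{tan}\mathcal S$ and $\mathcal K$ are Fourier multipliers, smooth and homogeneous of degree zero. Their symbols are injective.
Indeed, a null vector would give an exponentially decaying single layer potential of one frequency with zero Dirichlet or Neumann data on one side.
By \eqref{ell} and the energy identity it vanishes on that side. It then has zero trace, so it vanishes on the other side too, and the density is zero by the jump relation.
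By Mikhlin's theorem both operators are bounded below on $L^p$.

On a graph with small Lipschitz constant these operators are close in norm to the flat ones \cite{CMM}, and their commutators with Lipschitz cutoffs are compact.
A partition of unity shows that, on a $C^1$ boundary, $\mathcal S:L^p\to W^{1,p}$ and $\mathcal K:L^p\to L^p$ have closed range and finite dimensional kernel.
By \eqref{sph} they depend continuously on $E$. Deforming $E$ linearly to $I$, and using the results for the Laplacian \cite{FJR,V},
we find that both have index zero for every $p$. As the spaces are nested and dense in one another, the kernels do not depend on $p$.
For $p=2$ the energy identity shows that $\mathcal S$ is injective, and that $\ker\mathcal K=\mathcal S^{-1}(\R^m)$ has dimension $m$.
Hence $\mathcal S$ is invertible, and $\mathcal K$ maps onto the functions of mean zero, for every $p$.
With Lemma \ref{pot}, this gives $(\sR)_p$ and $(\sN)_p$ for $E$. \qed

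\end{document}
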